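\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{thm-restate}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\renewcommand\epsilon{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand{\cc}[1]{\ensuremath{\mathsf{#1}}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\N}{\mathbb{N}}
\DeclareMathOperator{\maxcsp}{MaxCSP}
\DeclareMathOperator{\maxpcsp}{MaxPCSP}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\lp}{lp}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\col}{col}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{The approximation threshold of a Max-CSP need not be attainable}
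\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Raghavendra showed that, under the Unique Games Conjecture, every Max-CSP has a threshold $\alpha$ such that ratio $\alpha-\epsilon$ is achievable in polynomial time and ratio $\alpha+\epsilon$ is \cc{NP}-hard~[STOC'08]. The general algorithm of Raghavendra and Steurer takes time doubly exponential in a power of $1/\epsilon$, and does not reach $\alpha$ itself~[FOCS'09].

We show that the $\epsilon$ cannot be removed. Unless $\cc{EXP}=\cc{NEXP}\cap\cc{coNEXP}$, there is a fixed Max-CSP with threshold $1/2$ whose optimum can be estimated within a factor of $1/2$ in polynomial time, but which has no polynomial-time $1/2$-approximation algorithm. Under a stronger assumption, such as the hardness of factoring $2^k+1$, ratio $1/2-\epsilon$ needs time exponential in a power of $1/\epsilon$. The same construction shows that the dichotomy of Nakajima and \v{Z}ivn\'y for maximum promise CSPs on graphs fails once several binary relations are allowed.
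\end{abstract}

\section{Introduction}

In a maximum constraint satisfaction problem (Max-CSP), one assigns values from a fixed finite domain to variables so as to satisfy as many constraints as possible. The best known example is \textsc{Max-Cut}, for which the SDP-based algorithm of Goemans and Williamson~\cite{GW95} is optimal~\cite{KKMO07} under Khot's Unique Games Conjecture (UGC)~\cite{Khot02}. Raghavendra extended this picture to all Max-CSPs~\cite{Rag08}: if $\alpha$ is the integrality ratio of the basic SDP, then ratio $\alpha+\epsilon$ is \cc{NP}-hard under the UGC. Raghavendra and Steurer gave a universal rounding scheme that achieves ratio $\alpha-\epsilon$ in time $\exp(\exp(\poly(1/\epsilon)))$ times a polynomial in the input size~\cite{RS09}. A proof of the UGC has recently been announced~\cite{OpenAI26}. This theory leaves one ratio unaccounted for, namely $\alpha$.

For promise problems, this ratio is often the one of interest. Nakajima and \v{Z}ivn\'y showed that, in a digraph with a directed cut of value $\rho$, one can efficiently find an undirected cut of value at least $\rho$, with no loss~\cite{NZ24}. They pointed out that the universal scheme cannot give such a guarantee, and designed a rounding scheme specific to the problem. They later generalised this algorithm~\cite{NZ25and}, and proved under the UGC that every maximum promise CSP (MaxPCSP) on undirected graphs is either solvable with no loss in polynomial time or \cc{NP}-hard~\cite{NZ25dich}. Their stated goal is to understand all other structures as well. Two questions arise. Can the $\epsilon$ in the universal scheme be removed, or at least be paid for with time $\poly(1/\epsilon)$? Does the dichotomy extend to all finite structures?

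\paragraph*{Contributions}

We answer both questions in the negative. (All notation is defined in~\cref{sec:prelims}.)

\begin{restatable}{theorem}{thmmain}\label{thm:main}
Suppose that $\cc{EXP}\neq\cc{NEXP}\cap\cc{coNEXP}$. Then there is a finite structure $\bD$ such that $\maxcsp(\bD)$ has a polynomial-time $(1/2-\epsilon)$-approximation algorithm for each $\epsilon>0$, is \cc{NP}-hard to approximate with any ratio above $1/2$, and has no polynomial-time $1/2$-approximation algorithm. Nor does it have a $(1/2-\epsilon)$-approximation algorithm running in time polynomial in the input size and $1/\epsilon$.
\end{restatable}

This follows from an unconditional theorem, which places an arbitrary \emph{unary} \cc{TFNP} problem at the threshold. In such a problem the input is $1^k$, a solution of length $\poly(k)$ always exists, and solutions can be checked in polynomial time. Factoring $2^k+1$ is an example.

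\begin{restatable}{theorem}{thmcsp}\label{thm:csp}
For every unary \cc{TFNP} problem $\Pi$ there is a finite structure $\bD$ such that the following hold for $\maxcsp(\bD)$.
\begin{enumerate}[label=(\alph*)]
\item Approximation with any ratio above $1/2$ is \cc{NP}-hard.
\item The basic LP has integrality ratio at least $1/2$. A $(1/2-\epsilon)$-approximate solution to an instance $J$ can be found in time $2^{O(1/\epsilon^2)}\poly(|J|)$.
\item Finding a $1/2$-approximate solution reduces to $\Pi$ in polynomial time. Conversely, $\Pi$ reduces to finding $1/2$-approximate solutions in time $k^{O(\log k)}$.
\item If a $(1/2-\epsilon)$-approximate solution can be found in time $f(1/\epsilon)\poly(|J|)$, with $f$ non-decreasing, then $\Pi$ has a randomised algorithm running in time $f(k^{O(1)})\,k^{O(\log k)}$.
\end{enumerate}
\end{restatable}

By~(b), the optimum can be \emph{estimated} within a factor of $1/2$ in polynomial time. The basic SDP is at least as tight as the basic LP, so a rounding scheme that matched its integrality ratio exactly would solve $\Pi$. If $\Pi$ has no randomised algorithm running in time $2^{k^{a}}$, for some $a>0$, then~(d) excludes $f(1/\epsilon)=2^{(1/\epsilon)^{a'}}$ for some $a'>0$. This matches~(b) up to the exponent.

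For promise problems we obtain the following.

\begin{restatable}{theorem}{thmpcsp}\label{thm:pcsp}
For every unary \cc{TFNP} problem $\Pi$ there is a finite template $(\bA,\bB)$, with only binary relations, such that the decision version of $\maxpcsp(\bA,\bB)$ is in \cc{P}, the search version reduces to $\Pi$ in polynomial time, and $\Pi$ reduces to the search version in time $k^{O(\log k)}$.

Hence, if $\cc{EXP}\neq\cc{NEXP}\cap\cc{coNEXP}$ and $\cc{NP}\neq\cc{coNP}$, then some MaxPCSP is neither solvable in polynomial time nor \cc{NP}-hard.
\end{restatable}

\begin{restatable}{theorem}{thmundec}\label{thm:undec}
If $\cc{P}\neq\cc{NP}$, then it is undecidable whether $\maxpcsp(\bA,\bB)$ is solvable in polynomial time. This holds for both versions of the problem, and for finite templates with only binary relations.
\end{restatable}

An assumption about total search problems is unavoidable for separations of this kind. Whenever an achievable value can be computed efficiently, finding an assignment of that value is a \cc{TFNP} problem. None of our results uses the UGC. Our structures are large and artificial, and we do not settle the Boolean case or the case of a single binary relation. The gap between our singly exponential lower bound and the doubly exponential bound of~\cite{RS09} also remains open.

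\smallskip
We now outline the construction. We encode $\Pi$ as the problem of tiling larger and larger squares. The LP relaxation assigns to a variable, in essence, a point $(a,h,x,y)\in[0,1]^4$. To round it we pick a uniformly random threshold $\theta$, and call the variable \emph{active} if $a<\theta\leq a+h$. An active variable receives the tile found at a position proportional to $(x/h,y/h)$. Moving the point by $\epsilon$ moves this position by about $\epsilon/h$, but the variable is active only with probability $h$. So the rounding loses $O(\epsilon)$ at every scale $h$. Ignoring the scales below $\epsilon$ costs $O(\epsilon)$ and needs only a tiling of side $1/\epsilon$, whereas an exact guarantee needs a tiling that grows with the instance.

The harder direction is to show that no algorithm can avoid the tiling. We build an instance that is perfectly satisfiable because a certain formula $\phi$ is satisfiable. Its variables describe events about an assignment to $\phi$, and any solution behaves locally like the rounding of a probability measure on these events. We repeatedly try to split an event into two parts of comparable measure, by conditioning on a variable of $\phi$. If this ever fails, then the likely values of the variables satisfy $\phi$. If it never fails, then after $O(\log n)$ rounds we have many disjoint events of comparable measure, one of which contains the threshold. Their unions trace out an $n\times n$ grid, on which the solution displays a tiling.

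\paragraph*{Related work}

The closest work is that of Larrauri~\cite{Lar25}, from whom we take the idea of encoding total search problems in a template by means of tilings. He proved, for promise CSPs in which all constraints must be satisfied, that rounding a feasible solution of the basic LP can be as hard as any \cc{TFNP} problem, and that solvability by the LP is undecidable. Those results do not give lower bounds on approximation, for two reasons. An instance accepted by the LP need not be satisfiable, whereas an approximation algorithm competes only with the true optimum. Also, a Max-CSP requires a rounding that degrades gracefully when the LP solution is imperfect.

Dalmau, Krokhin, and Manokaran~\cite{DKM18} connected rounding with linear loss to Lipschitz distributions of polymorphisms; \cref{lem:stable} below is a condition of this type. Conditioning on a few variables is a standard way to round LP and SDP hierarchies, cf.~\cite{BRS11}. Feige and Jozeph~\cite{FJ15} separated estimation from approximation for specially designed \cc{NP} optimisation problems, assuming that \cc{TFNP} is hard. \Cref{thm:csp} gives such a separation for a Max-CSP with fixed predicates. MaxPCSPs are a special case of the valued promise CSPs of Barto et al.~\cite{BBKVZ24}.

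\section{Preliminaries}\label{sec:prelims}

\paragraph*{Notation}
We write $[n]=\{1,\dots,n\}$ and $\N=\{0,1,\dots\}$. Logarithms are to base $2$. Reductions are Turing reductions. In a 3-CNF formula every clause has exactly three literals, not necessarily distinct.

\paragraph*{Problem definitions}
A \emph{structure} $\bA$ consists of a finite domain $A$ and a relation $S^{\bA}$ on $A$ for each of finitely many symbols $S$. An \emph{instance} $I$ consists of variables and a multiset of constraints $S(v_1,\dots,v_r)$. An \emph{$\bA$-assignment} maps the variables to $A$, and satisfies a constraint if it maps its tuple of variables into $S^{\bA}$. If $I$ has $m$ constraints, then $\cost_{\bA}(I)$ is the least number of constraints violated by an $\bA$-assignment, and $\opt_{\bA}(I)=m-\cost_{\bA}(I)$. In $\maxcsp(\bA)$, an \emph{$\alpha$-approximate solution} is an $\bA$-assignment that satisfies at least $\alpha\opt_{\bA}(I)$ constraints.

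A \emph{template} is a pair $(\bA,\bB)$ of structures with the same symbols and a homomorphism from $\bA$ to $\bB$. The \emph{search version} of $\maxpcsp(\bA,\bB)$ asks for a $\bB$-assignment that satisfies at least $\opt_{\bA}(I)$ constraints. The \emph{decision version} asks, given $I$ and an integer $\rho$, to distinguish $\opt_{\bA}(I)\geq\rho$ from $\opt_{\bB}(I)<\rho$.

\paragraph*{Linear programming}
The \emph{basic LP} has a probability distribution on $A$ for each variable. For each constraint $S(v_1,\dots,v_r)$ it has a distribution on $A^r$, whose $i$-th marginal is the distribution of $v_i$. The \emph{LP cost} of the constraint is the probability of $A^r\setminus S^{\bA}$. We let $\lp_{\bA}(I)$ be the minimum total LP cost, so $\lp_{\bA}(I)\leq\cost_{\bA}(I)$. The \emph{integrality ratio} is the infimum of $\opt_{\bA}(I)/(m-\lp_{\bA}(I))$.

\paragraph*{The PCP theorem}
We use the following form~\cite{AS98,ALMSS98}. There are a constant $\gamma\in(0,1)$ and a polynomial-time map $\phi\mapsto\psi$ on 3-CNF formulas such that $\psi$ is satisfiable if $\phi$ is, and otherwise $\psi$ has no good assignment. Here an assignment is \emph{good} if it satisfies more than a $1-\gamma$ fraction of the clauses. We fix $\gamma$ throughout.

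\paragraph*{Tilings}
A \emph{tile system} $\cT$ consists of a finite set $T$, a tile $t_0\in T$, and relations $T_{\mathrm h},T_{\mathrm v}\subseteq T^2$. A \emph{tiling} of a set of cells in $\N^2$ is a map $\tau$ from this set to $T$ such that
\[
\tau(0,0)=t_0,\qquad(\tau(i,j),\tau(i+1,j))\in T_{\mathrm h},\qquad(\tau(i,j),\tau(i,j+1))\in T_{\mathrm v},
\]
whenever the cells in question belong to the set. An \emph{$n$-tiling} is a tiling of $\{0,\dots,n\}^2$. We call $\cT$ \emph{total} if it has an $n$-tiling for every $n$.

We recall the classical encoding of computations, in which rows are successive configurations~\cite{Wang61,BGG97}. From a nondeterministic Turing machine $\cM$, started on a blank tape, one can compute a tile system $\cT_{\cM}$ with two properties. An $n$-tiling can be computed in polynomial time from a run of $2n+2$ steps, and a run of $n$ steps can be computed in polynomial time from a $(2n+2)$-tiling. The next lemma is essentially in~\cite{Lar25}.

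\begin{lemma}\label{lem:tiles}
For every unary \cc{TFNP} problem $\Pi$ there is a total tile system such that finding an $n$-tiling, given $1^n$, is polynomial-time equivalent to $\Pi$.
\end{lemma}

\begin{proof}
For $k=1,2,\dots$ in turn, let $\cM$ guess a solution of $\Pi$ on $1^k$, check it, and halt if it is wrong. Solutions for all $k\leq 2n+2$ yield a run of $2n+2$ steps. Conversely, any run that lasts for a suitable $\poly(k)$ steps contains a solution for $1^k$. So $\cT_{\cM}$ is as required.
\end{proof}

\section{Results}

In \cref{sec:analysis} we associate with every tile system $\cT$ a template $(\bA,\bB)$. It has only binary relations, it can be computed from $\cT$, and it satisfies the three lemmas below. In this section we derive our theorems from them.

\begin{restatable}[Rounding lemma]{lemma}{lemround}\label{lem:round}
Given an instance $I$ with $m$ constraints and an $n$-tiling, with $n\geq1$, one can find in polynomial time a $\bB$-assignment that violates at most $\lp_{\bA}(I)/4+m/n$ constraints.
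\end{restatable}

\begin{restatable}[Decoding lemma]{lemma}{lemdecode}\label{lem:decode}
Given a 3-CNF formula $\phi$ and $n\geq2$, one can construct in time $|\phi|^{O(\log n)}$ an instance $I(\phi,n)$ with the following properties. If $\phi$ is satisfiable, then $\cost_{\bA}(I(\phi,n))=0$. From a $\bB$-assignment that violates no constraint, one can compute in time $|\phi|^{O(\log n)}$ either an $n$-tiling or a satisfying assignment of $\phi$.
\end{restatable}

\begin{restatable}[Robust decoding lemma]{lemma}{lemrobust}\label{lem:robust}
There is a constant $b\geq2$ such that, given a 3-CNF formula $\psi$ and $n\geq2$, one can construct in time $|\psi|^{O(\log n)}$ an instance $I'(\psi,n)$ with the following properties. If $\psi$ is satisfiable, then $\cost_{\bA}(I'(\psi,n))=0$. From a $\bB$-assignment that violates at most an $n^{-b}$ fraction of the constraints, one can compute in time $|\psi|^{O(\log n)}$, with probability at least $1/2$, either an $n$-tiling or a good assignment of $\psi$.
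\end{restatable}

We begin with the promise problems, since these need no further construction.

\begin{proof}[Proof of \cref{thm:pcsp}]
Take $\cT$ from \cref{lem:tiles}. With a $4m$-tiling, \cref{lem:round} gives a $\bB$-assignment with at most $(\lp_{\bA}(I)+1)/4$ violations. The number of violations is an integer, so it is at most $\lceil\lp_{\bA}(I)\rceil\leq\cost_{\bA}(I)$. Thus the search version reduces to $\Pi$. Since $\cT$ is total, such an assignment always exists, and so the decision version is solved by testing whether $\lp_{\bA}(I)\leq m-\rho$.

Conversely, let $\phi$ be a formula of size $\poly(n)$ whose satisfying assignments encode the $n$-tilings. It is satisfiable, so a solution of the search version on $I(\phi,n)$ violates no constraint. Both outcomes of \cref{lem:decode} give an $n$-tiling. Taking $n=\poly(k)$ solves $\Pi$ in time $k^{O(\log k)}$.

For the last claim, let $\mathcal L\in(\cc{NEXP}\cap\cc{coNEXP})\setminus\cc{EXP}$, with certificates for both answers that can be checked in time $O(2^{|x|^c})$. Let $k(x)$ be the integer with binary expansion $1x0^{|x|^c}$. Define $\Pi$ to ask, on input $1^{k(x)}$, for a certificate of $x\in\mathcal L$ or of $x\notin\mathcal L$, and to be trivial on other inputs. An algorithm for $\Pi$ with running time $k^{O(\log k)}$ would put $\mathcal L$ in \cc{EXP}, so the search version is not solvable in polynomial time. It reduces to a \cc{TFNP} problem, so it is not \cc{NP}-hard unless $\cc{NP}=\cc{coNP}$~\cite{MP91}.
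\end{proof}

\begin{proof}[Proof of \cref{thm:undec}]
Let $\cM$ be a deterministic machine and take $\cT=\cT_{\cM}$. If $\cM$ runs forever, then $n$-tilings can be computed in time $\poly(n)$, and both versions are solvable in polynomial time as above. If $\cM$ halts, then for some $n_0\geq 2$ there is no $n_0$-tiling. By \cref{lem:decode}, the map $\phi\mapsto I(\phi,n_0)$ is then a polynomial-time reduction from \textsc{3-Sat} to the decision version, with $\rho=m$. So both versions are \cc{NP}-hard.
\end{proof}

We now remove the promise. The idea is to offer two ways of scoring. The first uses $\bA$ and earns full marks, but requires solving a hard formula. The second uses $\bB$ and earns half marks.

Fix $q$ with $(1-\gamma)^q\leq1/4$. The domain of $\bD$ is
\[
\{\mathrm{on},\mathrm{off}_0,\mathrm{off}_1\}\times A\times B\times\{0,1\},
\]
and we call the four components of a value its \emph{mode}, \emph{$A$-part}, \emph{$B$-part}, and \emph{bit}. Let $S$ be a symbol of the template, let $s\in\{0,1\}$, and let $\Lambda$ be a conjunction of $q$ clauses on three formal arguments each. The structure $\bD$ has a predicate $Q_{S,s,\Lambda}(c,v,v',z_1,\dots,z_{3q})$, which holds in exactly two cases:
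\begin{itemize}
\item the mode of $c$ is $\mathrm{on}$, the $A$-parts of $(v,v')$ lie in $S^{\bA}$, and the bits of $z_1,\dots,z_{3q}$ satisfy $\Lambda$;
\item the mode of $c$ is $\mathrm{off}_s$, and the $B$-parts of $(v,v')$ lie in $S^{\bB}$.
\end{itemize}
We say that $c$ \emph{controls} this constraint, and that $s$ is its \emph{index}.

\begin{lemma}\label{lem:value}
For every instance $J$ of $\maxcsp(\bD)$ with $m$ constraints there is a number $e(J)\geq m/4$ such that $m-\lp_{\bD}(J)\leq2e(J)$. Given $J$ and an $n$-tiling, one can find in polynomial time an assignment that satisfies at least $e(J)-m/n$ constraints.
\end{lemma}

\begin{proof}
Let $I$ be obtained from $J$ by replacing each constraint $Q_{S,s,\Lambda}(c,v,v',\dots)$ with $S(v,v')$. Let $m_s(c)$ be the number of constraints of index $s$ controlled by $c$, and put
\[
m(c)=\max(m_0(c),m_1(c)),\qquad W=\sum_c m(c),\qquad e(J)=W-\lp_{\bA}(I)/4.
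\]
As $W\geq m/2$ and $\lp_{\bA}(I)\leq m$, we have $e(J)\geq m/4$. Choose the $B$-parts by \cref{lem:round}, and give each $c$ the mode $\mathrm{off}_s$ for which $m_s(c)$ is larger. This satisfies at least $e(J)-m/n$ constraints.

Now take any LP solution for $J$. Projecting it to the $A$-parts gives an LP solution for $I$. Suppose that $c$ has the modes $\mathrm{on},\mathrm{off}_0,\mathrm{off}_1$ with probabilities $p,p_0,p_1$. Consider a constraint of index $s$ controlled by $c$, whose counterpart in $I$ has LP cost $\epsilon$. It is satisfied with probability at most
\[
\min(p,1-\epsilon)+p_s\leq\frac{1+p}{2}+p_s-\frac{\epsilon}{2}.
\]
Over the constraints controlled by $c$, the first two terms on the right sum to at most $m(c)(1+p+p_0+p_1)=2m(c)$. Hence $m-\lp_{\bD}(J)\leq2W-\lp_{\bA}(I)/2=2e(J)$.
\end{proof}

\begin{proof}[Proof of \cref{thm:csp}]
Take $\cT$ from \cref{lem:tiles}, and write $\opt=\opt_{\bD}(J)$. As $\cT$ is total, letting $n\to\infty$ in \cref{lem:value} gives
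\[
m/4\leq e(J)\leq\opt\leq m-\lp_{\bD}(J)\leq2e(J).
\]
So the integrality ratio is at least $1/2$. A $\lceil4/\epsilon\rceil$-tiling can be found by exhaustive search in time $2^{O(1/\epsilon^2)}$. It gives value at least $\opt/2-\epsilon m/4\geq(1/2-\epsilon)\opt$, which proves~(b). A $4m$-tiling gives value at least $\opt/2-1/4$, and therefore at least $\opt/2$ by integrality. This proves the first half of~(c).

For the hardness results, let $I$ be an instance of the template and $\psi$ a 3-CNF formula. The instance $J(I,\psi)$ has the variables of $I$, the variables of $\psi$, and one new variable $c$. For every constraint $S(v,v')$ of $I$, every $s\in\{0,1\}$, and every $q$-tuple of clauses of $\psi$, it has the constraint $Q_{S,s,\Lambda}(c,v,v',z_1,\dots,z_{3q})$, where $\Lambda(z_1,\dots,z_{3q})$ is the conjunction of these clauses. It has three properties.
\begin{enumerate}[label=(\roman*)]
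\item If $\psi$ is satisfiable and $\cost_{\bA}(I)=0$, then all constraints can be satisfied.
\item If $c$ is on and the bits are not a good assignment of $\psi$, then at most a $1/4$ fraction of the constraints is satisfied.
\item If $c$ is off and the $B$-parts violate an $\eta$ fraction of the constraints of $I$, then exactly a $(1-\eta)/2$ fraction of the constraints is satisfied.
\end{enumerate}
Let $I$ be a fixed non-empty instance with $\cost_{\bA}(I)=0$. By the PCP theorem, it is \cc{NP}-hard to tell whether all, or at most half, of the constraints of $J(I,\psi)$ can be satisfied. This proves~(a).

For the second half of~(c), we use a $1/2$-approximation oracle to do the following: given $\phi$ and $n$, either find an $n$-tiling or decide whether $\phi$ is satisfiable. Compute $\psi$ from $\phi$ by the PCP theorem, and call the oracle on $J(I(\psi,n),\psi)$. If $\phi$ is satisfiable, then by~(i) the answer satisfies at least half of the constraints. By~(ii) and~(iii), either its bits are a good assignment of $\psi$, or its $B$-parts satisfy all of $I(\psi,n)$. In the latter case \cref{lem:decode} gives an $n$-tiling or a good assignment. So if we obtain neither, then $\phi$ is unsatisfiable, and if we obtain a good assignment, then $\phi$ is satisfiable.

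Apply this to the formulas of size $\poly(n)$ which state that some $n$-tiling has a binary encoding with a given prefix. Either some call returns an $n$-tiling, or the answers let us build one bit by bit. The total time is $n^{O(\log n)}$, and $n=\poly(k)$ suffices to solve $\Pi$.

For~(d), run the given algorithm on $J(I'(\psi,n),\psi)$ instead, with $\epsilon=n^{-b}/2<1/4$. If $\phi$ is satisfiable, then by (i)--(iii) either the bits are a good assignment, or the $B$-parts violate at most an $n^{-b}$ fraction of $I'(\psi,n)$. In the latter case we apply \cref{lem:robust}, repeating it $n$ times so that it fails with probability at most $2^{-n}$. The search for an $n$-tiling then proceeds as before, in time $f(2n^b)\,n^{O(\log n)}$.
\end{proof}

\begin{proof}[Proof of \cref{thm:main}]
Apply \cref{thm:csp} to the problem $\Pi$ defined at the end of the proof of \cref{thm:pcsp}, which has no algorithm running in time $k^{O(\log k)}$. For the last claim, note that a $(1/2-\epsilon)$-approximate solution is $1/2$-approximate when $\epsilon<1/(2m)$.
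\end{proof}

\section{Analysis}\label{sec:analysis}

In this section we define the template and prove \cref{lem:round,lem:decode,lem:robust}. Fix a tile system $\cT$, and put $M=10^5$ and $K=2^{20}$. We have not tried to optimise these constants.

\paragraph*{Readings}
A \emph{seed} is a triple $\omega=(\theta,\zeta,\xi)\in(0,1]\times[1,2)\times[0,1)$, and a \emph{point} is a vector $p=(a,h,x,y)\in[0,1]^4$. The \emph{status} of $p$ is \emph{low} if $\theta\leq a$, \emph{high} if $\theta>a+h$, and \emph{active} otherwise. An active point has $h>0$, and we define its \emph{unit} to be $\delta=2^{\lfloor\log(\zeta h)\rfloor-12}$. Thus
\begin{equation}\label{eq:unit}
2^{11}<h/\delta<2^{13}.
\end{equation}
For an active point we also put
\[
u_x=\lfloor x/\delta+\xi\rfloor,\qquad u_y=\lfloor y/\delta+\xi\rfloor,
\]
and call $(\lfloor u_x/M\rfloor,\lfloor u_y/M\rfloor)$ its \emph{cell}. The \emph{reading} of $p$ is its status, together with $(u_x,u_y)$ if it is active.

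\begin{lemma}\label{lem:stable}
For a uniformly random seed, two points $p,p'$ have different readings with probability at most $2^{15}\|p-p'\|_\infty$.
\end{lemma}

\begin{proof}
Let $\epsilon=\|p-p'\|_\infty$ and assume that $h\leq h'$. The statuses differ only if $\theta$ lies between $a$ and $a'$, or between $a+h$ and $a'+h'$. This has probability at most $3\epsilon$. Both points are active with probability at most $h$, and this event depends only on $\theta$. We may thus assume that $h>0$.

The units differ only if $(\log\zeta+\log h,\ \log\zeta+\log h']$ contains an integer. As $\log\zeta$ has density at most $2\ln2$ on $[0,1)$, this has probability at most $2\ln(h'/h)\leq2\epsilon/h$. If both units equal $\delta$, then each of $u_x,u_y$ differs with probability at most $\epsilon/\delta\leq2^{13}\epsilon/h$ over the choice of $\xi$. The total is at most
\[
3\epsilon+h\left(\frac{2\epsilon}{h}+\frac{2^{14}\epsilon}{h}\right)\leq2^{15}\epsilon.\qedhere
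\]
\end{proof}

\paragraph*{The template}
Let $A_0=\{0,1\}^4$, and let
\[
B_0=\{\mathrm{low},\mathrm{high}\}\cup\bigl(\{0,\dots,M\}\times\mathbb{Z}_M\times T\bigr)
\]
be the set of \emph{labels}. If $p$ is not active, then its label $g_{\omega,\tau}(p)$ is its status. If $p$ is active and $\tau$ is a tiling defined on its cell, then
\[
g_{\omega,\tau}(p)=\bigl(\min(u_x,M),\ u_x\bmod M,\ \tau(\text{cell of }p)\bigr).
\]
We call such a label \emph{active}, and call its components its \emph{size}, \emph{residue}, and \emph{tile}. The labels $\mathrm{low}$ and $\mathrm{high}$ have size $0$.

For a non-empty $R\subseteq A_0^5$, let $\widehat R\subseteq B_0^5$ consist of all tuples $(g_{\omega,\tau}(p_1),\dots,g_{\omega,\tau}(p_5))$, where $(p_1,\dots,p_5)\in\conv(R)$, $\omega$ is a seed, and $\tau$ is a tiling of the set of cells of the active $p_i$.

The template has domains $A=A_0^5$ and $B=[K]\times B_0^5$. It has a binary symbol $S=(R,i,j)$ for each non-empty $R\subseteq A_0^5$, each $i\in[5]$, and each $j\in[K]$, with
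\begin{align*}
S^{\bA}&=\{(\mathbf a,\mathbf a'):\ \mathbf a\in R\text{ and }a_i=a'_1\},\\
S^{\bB}&=\{((j',\mathbf b),(j'',\mathbf b')):\ j'\neq j,\text{ or }(\mathbf b\in\widehat R\text{ and }b_i=b'_1)\}.
\end{align*}
The component in $[K]$ serves only to divide the loss of the rounding by $K$.

By~\eqref{eq:unit}, every active point of $A_0$ has cell $(0,0)$. So, for any seed and $\tau(0,0)=t_0$, the map $\mathbf a\mapsto(1,g_{\omega,\tau}(a_1),\dots,g_{\omega,\tau}(a_5))$ is a homomorphism from $\bA$ to $\bB$.

The template can be computed from $\cT$. Indeed, for each element of $\conv(R)$ and each seed, record the five statuses, sizes, and residues. Record also which cells equal $(0,0)$, which coincide, and which are the right or upper neighbours of which. The set of records that occur is finite and independent of $\cT$, so it can be built into the algorithm. Together with $\cT$ it determines $\widehat R$.

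\lemround*

\begin{proof}
Let $\tau$ be the given tiling, and solve the basic LP. The distribution of a variable $v$ has an expectation $(p_{v,1},\dots,p_{v,5})$, which is a tuple of five points. Choose $\omega$ and $j'\in[K]$ uniformly at random, and assign to $v$ the value
\[
(j',g_{\omega,\tau}(p_{v,1}),\dots,g_{\omega,\tau}(p_{v,5})).
\]
If an active point has its cell outside $\{0,\dots,n\}^2$, then we use the label $\mathrm{low}$ instead and say that the point \emph{overflows}. By~\eqref{eq:unit}, the coordinates of its cell are at most $(2^{13}/h+1)/M\leq1/h$. So a point can overflow only if $h<1/n$, and it does so with probability at most $1/n$.

Consider a constraint $S(v,v')$ with $S=(R,i,j)$ and LP cost $\epsilon$. The distribution of $v$ has mass at least $1-\epsilon$ on $R$. Moving the remaining mass into $R$ gives $(p_1,\dots,p_5)\in\conv(R)$ with $\|p_{v,l}-p_l\|_\infty\leq\epsilon$ for all $l\in[5]$. We also have $\|p_{v,i}-p_{v',1}\|_\infty\leq\epsilon$. If each of these six pairs of points has equal readings and no $p_{v,l}$ overflows, then the constraint is satisfied. It is also satisfied whenever $j'\neq j$. By \cref{lem:stable}, it is violated with probability at most
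\[
\frac{6\cdot2^{15}\epsilon+5/n}{K}\leq\frac{\epsilon}{4}+\frac1n.
\]
Summing over the constraints gives the claimed bound in expectation.

To derandomise, note that the status of a point changes at no more than two values of $\theta$, and its unit at no more than one value of $\zeta$. For each unit, $(u_x,u_y)$ changes at no more than two values of $\xi$. These rational values cut the space of seeds into polynomially many boxes, inside each of which all readings are constant. We try one seed from the interior of each box, together with every $j'$.
\end{proof}

\paragraph*{The hard instance}
Let $\phi$ have $N$ variables. Put $r=\lceil\log(1000n)\rceil$ and $d=Mr=O(\log n)$. An \emph{event} is a subset of $\Omega=\{0,1\}^N$ that is computed by a decision list of length at most $d+1$, that is, by a sequence of at most $d+1$ rules ``if this literal is true, output this bit'' followed by a default output. We identify a literal with the set on which it is true.

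A \emph{query} is a quadruple $w=(G,H,X,Y)$ of events. We call $P=(G,H)$ its \emph{gate} and also write $w=(P,X,Y)$. For $z\in\Omega$, let $w(z)\in A_0$ be the vector of the indicators of the four events at $z$. A \emph{test} consists of five queries $w_1,\dots,w_5$ and a clause $C$ of $\phi$. Its relation is
\[
R=\{(w_1(z),\dots,w_5(z)):\ z\in\Omega\text{ satisfies }C\}.
\]

The instance $I(\phi,n)$ has a variable for each query and a variable for each test. For each test $e$ as above, it has the $5K$ constraints $S(e,w_i)$ with $S=(R,i,j)$, $i\in[5]$, and $j\in[K]$. There are $|\phi|^{O(d)}$ tests, and each $R$ can be computed by trying the values of $O(d)$ variables. So the construction takes time $|\phi|^{O(\log n)}$. If $z$ satisfies $\phi$, then the assignment $w\mapsto(w(z),\dots,w(z))$, $e\mapsto(w_1(z),\dots,w_5(z))$ satisfies every constraint in $\bA$.

Now fix a $\bB$-assignment. Let $\beta(w)\in B_0$ be the first of the five labels assigned to the query $w$. A test $e$ \emph{passes} if its $5K$ constraints are satisfied. In that case, taking $j$ to be the first component of the value of $e$ shows that $(\beta(w_1),\dots,\beta(w_5))\in\widehat R$. So there are a probability measure $\mu$ on the assignments that satisfy $C$, a seed $\omega$, and a tiling $\tau$ of the relevant cells, such that
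\[
\beta(G,H,X,Y)=g_{\omega,\tau}(\mu(G),\mu(H),\mu(X),\mu(Y))
\]
for each of the five queries. We call this a \emph{realisation} of these queries. To realise fewer than five queries we repeat one of them, and the clause is arbitrary unless we name it. Different tests may have unrelated realisations, so each argument below uses one realisation at a time.

Within a realisation, queries with the same gate have the same status and the same unit. The \emph{status of a gate} $P$ is that of $\beta(P,\emptyset,\emptyset)$. We write $\sigma_P(E)$ for the size of $\beta(P,E,\emptyset)$. Suppose that $P$ is active, with unit $\delta$, in a realisation that includes $(P,E,\emptyset)$. Then $\sigma_P(E)=\min(\lfloor\mu(E)/\delta+\xi\rfloor,M)$. This is monotone in $\mu(E)$, and
\begin{equation}\label{eq:size}
|\sigma_P(E)-\mu(E)/\delta|<1\qquad\text{if }\sigma_P(E)<M.
\end{equation}
Note also that $P$ is active in any realisation that includes a query $(P,E,\emptyset)$ of positive size.

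\medskip
In the next four lemmas we assume that all tests pass. Let $E$ be a conjunction of at most $d$ literals, and let $P$ be a gate. A literal $\ell$ is \emph{light} if $\sigma_P(E\cap\ell)<\sigma_P(E)/10$. A variable \emph{splits} $E$ if neither of its literals is light. Let $z^E\in\Omega$ be an assignment which, for every variable that does not split $E$, makes one of its light literals false.

\begin{lemma}\label{lem:split}
Suppose that $\sigma=\sigma_P(E)$ satisfies $100<\sigma<M$.
\begin{enumerate}[label=(\alph*)]
\item If the variable of a literal $\ell$ splits $E$, then $10<\sigma_P(E\cap\ell)<\sigma$.
\item If no variable of a clause $C$ splits $E$, then $z^E$ satisfies $C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For~(a), realise $(P,E,\emptyset)$, $(P,E\cap\ell,\emptyset)$, and $(P,E\cap\neg\ell,\emptyset)$. All three sizes are below $M$ by monotonicity. By~\eqref{eq:size}, the last two sum to less than $\sigma+3$. Each of them is at least $\sigma/10>10$, so each is less than $\sigma$.

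For~(b), suppose that $z^E$ violates $C=\ell_1\vee\ell_2\vee\ell_3$. Then all three literals are light. Realise $(P,E,\emptyset)$ and the three queries $(P,E\cap\ell_i,\emptyset)$, using the clause $C$. Since $\mu$ is supported on assignments that satisfy $C$, we have $\mu(E)\leq\sum_i\mu(E\cap\ell_i)$. By~\eqref{eq:size} this gives $\sigma-1<3\sigma/10+3$, which contradicts $\sigma>100$.
\end{proof}

Consider a binary decision tree of depth at most $d$ on the variables of $\phi$. We identify each node with the conjunction of the literals on the path to it. Let $E_1,\dots,E_L$ be the leaves from left to right, and let $X_i=E_1\cup\dots\cup E_i$, with $X_0=\emptyset$ and $X_L=\Omega$. Each $X_i$ is an event: its decision list follows the path to $E_i$, and outputs $0$ exactly when the assignment leaves this path to the right.

\begin{lemma}\label{lem:gate}
One of the gates $P_i=(X_{i-1},E_i)$, $i\in[L]$, is active.
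\end{lemma}

\begin{proof}
In a realisation, $P_i$ is low if $\theta\leq\mu(X_{i-1})$ and high if $\theta>\mu(X_i)$. As $0<\theta\leq1$, the gate $P_1$ is not low and the gate $P_L$ is not high. Realising $(P_i,\emptyset,\emptyset)$ together with $(P_{i+1},\emptyset,\emptyset)$ shows that if $P_i$ is high, then $P_{i+1}$ is not low. So the first gate that is not high is active.
\end{proof}

We say that a gate $P$ \emph{fits} the tree if $100<\sigma_P(E_i)<M$ for every leaf $E_i$.

\begin{lemma}\label{lem:zoom}
Suppose that $10<\sigma_P(E_i)\leq100$ for all $i\in[L]$, and that $P'=(X_{j-1},E_j)$ is active. Then $P'$ fits the tree.
\end{lemma}

\begin{proof}
Realise $(P,E_i,\emptyset)$, $(P,E_j,\emptyset)$, $(P',\emptyset,\emptyset)$, and $(P',E_i,\emptyset)$. Let $\delta$ and $\delta'$ be the units of $P$ and $P'$. By~\eqref{eq:size}, both $\mu(E_i)/\delta$ and $\mu(E_j)/\delta$ lie in $(10,101)$. By~\eqref{eq:unit}, $\mu(E_j)/\delta'$ lies in $(2^{11},2^{13})$. Hence
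\[
202<2^{11}\cdot\frac{10}{101}<\frac{\mu(E_i)}{\delta'}<2^{13}\cdot\frac{101}{10}<82740,
\]
and so $202\leq\sigma_{P'}(E_i)\leq82740$.
\end{proof}

\begin{lemma}\label{lem:read}
If a gate $P$ fits a tree with $L\geq1000n$ leaves, then an $n$-tiling can be computed from the labels $\beta(P,X_i,X_j)$ in time $\poly(L)$.
\end{lemma}

\begin{proof}
Realising $(P,\emptyset,\emptyset)$ together with $(P,E_1,\emptyset)$ shows that $\beta(P,X_0,X_0)$ is active, with residue $0$ and tile $t_0$. Put $U_0=0$. For $i\in[L]$, let $U_i$ be the least integer above $U_{i-1}$ that is congruent modulo $M$ to the residue of $\beta(P,X_i,\emptyset)$. Put $\col(i)=\lfloor U_i/M\rfloor$.

Consider any realisation that includes the three queries
\begin{equation}\label{eq:three}
(P,E_i,\emptyset),\qquad(P,X_{i-1},\emptyset),\qquad(P,X_i,\emptyset).
\end{equation}
In it $P$ is active, so the residue used to define $U_i$ exists. Write $u(X)=\lfloor\mu(X)/\delta+\xi\rfloor$. By~\eqref{eq:size} we have $100<\mu(E_i)/\delta<M$, and so $u(X_i)-u(X_{i-1})\in[100,M]$. Moreover, $u(X_{i-1})\equiv U_{i-1}$ and $u(X_i)\equiv U_i$ modulo $M$. It follows that $U_i-U_{i-1}=u(X_i)-u(X_{i-1})\geq100$, and that
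\begin{equation}\label{eq:step}
\lfloor u(X_i)/M\rfloor-\lfloor u(X_{i-1})/M\rfloor=\col(i)-\col(i-1)\in\{0,1\}.
\end{equation}
In particular $\col(0)=0$ and $\col(L)\geq\lfloor100L/M\rfloor\geq n$.

Let $t(i,j)$ be the tile of $\beta(P,X_i,X_j)$. Realise~\eqref{eq:three} together with $(P,X_{i-1},X_j)$ and $(P,X_i,X_j)$. The cells of these two queries have the same second coordinate, and their first coordinates differ by~\eqref{eq:step}. So $t(i-1,j)=t(i,j)$ if $\col(i-1)=\col(i)$, and $(t(i-1,j),t(i,j))\in T_{\mathrm h}$ otherwise.

The number $u_y$ is obtained from $y$ exactly as $u_x$ is from $x$. Realising~\eqref{eq:three} together with $(P,X_j,X_{i-1})$ and $(P,X_j,X_i)$ therefore gives the same statement for $t(j,i-1)$, $t(j,i)$, and $T_{\mathrm v}$. Hence $(\col(i),\col(j))\mapsto t(i,j)$ is well defined, and is a tiling of a square that contains $\{0,\dots,n\}^2$.
\end{proof}

\lemdecode*

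\begin{proof}
It remains to describe the decoder. It maintains a tree and a gate $P$ that fits it. Initially the tree has the single leaf $\Omega$, and $P=(\emptyset,\Omega)$. This gate is active by \cref{lem:gate}. Realising $(P,\emptyset,\emptyset)$ with $(P,\Omega,\emptyset)$ and using~\eqref{eq:unit} gives $2^{11}\leq\sigma_P(\Omega)\leq2^{13}$, so it fits. The decoder then performs $r$ rounds, each of two steps.
\begin{enumerate}
\item While some leaf $E$ has $\sigma_P(E)>100$, find a variable that splits $E$ and branch on it at $E$. If there is no such variable, output $z^E$ and stop.
\item Replace $P$ with an active gate given by \cref{lem:gate}.
\end{enumerate}
If the decoder stops in the first step, then $z^E$ satisfies $\phi$ by \cref{lem:split}(b). Otherwise, every leaf present at the start of the round is split, so the number of leaves at least doubles. By \cref{lem:split}(a), sizes strictly decrease along each path, so the depth grows by at most $M$. By the same lemma, the step ends with $10<\sigma_P(E)\leq100$ for all leaves $E$. The new gate thus fits the new tree, by \cref{lem:zoom}.

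After $r$ rounds the tree has depth at most $d$. It has at least $2^r\geq1000n$ leaves, and at most $2^d=\poly(n)$. \Cref{lem:read} now gives an $n$-tiling.
\end{proof}

The decoder relies on a tiny fraction of the tests, and an assignment with few violations might fail exactly those. To prevent this, we choose the branching variables at random.

\lemrobust*

\begin{proof}
Let $\psi$ have $\kappa$ clauses, and define events, queries, and tests for $\psi$ as before. An \emph{occurrence} is a clause together with one of its three positions, and so it names a variable. A \emph{plan} assigns an occurrence to each internal node of the complete binary tree of depth $d$, which turns it into a decision tree. Under a plan, a node $\nu$ defines two events: its conjunction $E_\nu$, and the set $X_\nu$ of assignments whose path goes through $\nu$ or passes to the left of it. Both depend only on the occurrences at the proper ancestors of $\nu$.

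A \emph{shape} is a list of $20$ expressions. Each has one of the forms
\[
\emptyset,\qquad E_\nu,\qquad X_\nu,\qquad E_\nu\cap(\text{the $i$-th literal of }C),
\]
where $\nu$ is a node, $i\in[3]$, and $C$ is a placeholder. A shape, a plan, and a clause $C$ determine five queries, and hence a test with clause $C$. The number $Z$ of shapes is $2^{O(d)}$.

For each shape, fix a set of exactly $20d$ internal nodes that contains the proper ancestors of all nodes mentioned in it. Take one test for each of the $(3\kappa)^{20d}\kappa$ ways of choosing occurrences at these nodes and a clause $C$. The instance $I'(\psi,n)$ has a variable for every query, and encodes this multiset of tests as before, with one new variable and $5K$ constraints per test. Its size is $|\psi|^{O(\log n)}$, and its $\bA$-cost is $0$ if $\psi$ is satisfiable. If a $\bB$-assignment violates at most an $n^{-b}$ fraction of the constraints, then at most a $5Kn^{-b}$ fraction of the tests fail.

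We modify the first step of the decoder. At a leaf $E$, consider the occurrences whose variable splits $E$. If there are fewer than $\gamma\kappa/2$, output $z^E$ and stop. Otherwise, choose one uniformly at random and branch on its variable. The decoder gives up if the depth would exceed $d$, or if any other step cannot be carried out.

For the analysis, once the decoder has finished, extend its choices to a plan $\pi$ by giving all other nodes uniformly random occurrences. Each node receives its occurrence once. Conditioned on all earlier choices, it receives any given occurrence with probability at most $2/(\gamma\kappa)$. So $\pi$ takes given values on a given set of $20d$ nodes with probability at most
\[
\left(\frac{2}{\gamma\kappa}\right)^{20d}=\left(\frac6\gamma\right)^{20d}(3\kappa)^{-20d}.
\]
Let $\Phi$ be the sum, over all shapes, of the fraction of clauses $C$ for which the test determined by that shape, $\pi$, and $C$ fails. Every shape contributes the same number of tests to the instance, so
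\[
\mathbb{E}[\Phi]\leq(6/\gamma)^{20d}\cdot Z\cdot5Kn^{-b}.
\]
As $d=O(\log n)$, we can fix $b$ so that this is at most $\gamma/4$ for all $n\geq2$. By Markov's inequality, $\Phi\leq\gamma/2$ with probability at least $1/2$. Assume that this holds.

Consider the realisations used in \cref{lem:split}(a), in \cref{lem:gate,lem:zoom,lem:read}, and for the initial gate. They involve only the events $\emptyset$, $E_\nu$, and $X_\nu$, for nodes $\nu$ of the decoder's tree, and they allow an arbitrary clause. Each of them thus corresponds to a shape, and it exists because the test of that shape passes for at least one clause. So these statements hold along the whole run, and the decoder never gives up. If it completes $r$ rounds, then it finds an $n$-tiling.

Suppose instead that it outputs $z^E$. For the current $P$ and $E$, the tests used in \cref{lem:split}(b) all have one shape. So the conclusion of \cref{lem:split}(b) holds for all but at most $\gamma\kappa/2$ clauses. Fewer than $\gamma\kappa/2$ clauses contain a variable that splits $E$. Hence $z^E$ violates fewer than $\gamma\kappa$ clauses, and it is good.
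\end{proof}

\end{document}
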